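\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem*{thmu}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jw}{\langle v_0\rangle}
\newcommand{\ee}{\mathbf e}
\newcommand{\zz}{\mathbf z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Fa}{F^{\mathrm a}}
\newcommand{\Fin}{F^{\mathrm{in}}}
\newcommand{\vt}{\vartheta}

\title{Derivation of neoclassical transport in tokamaks and stellarators from the Landau equation}
\author{Claude}
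\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonlinear Landau equation with Coulomb interactions in a strong toroidal magnetic field $B/\eps$, over times of order $\eps^{-2}$. On this scale collisions carry particles and heat across the magnetic surfaces. We prove that every smooth solution of the neoclassical transport equations gives, up to $O(\eps)$, the density and temperature of an exact solution with well prepared initial data. The profiles need not be close to constants. The field is either axisymmetric, or three-dimensional with a constant Diophantine rotational transform. The transport matrix is characterized by a drift-kinetic equation. It is symmetric, and the particle flux vanishes for all gradients exactly on quasi-symmetric surfaces. The main step is a stability estimate over $\eps^{-2}$ collision times, which uses neither a symmetry of the field nor any damping of the fluid modes.
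\end{abstract}

\section{Introduction}

A magnetized plasma evolves on widely separated time scales. Its particles turn around the field lines in a time $\eps$, travel along them and collide in a time of order one, and need a time $\eps^{-2}$ to cross the magnetic surfaces. The last scale measures how well a fusion device confines particles and heat against collisions. Taking it as the unit of time, we consider the Landau equation
\begin{equation}\label{Landau}
\eps^2\partial_tF+v\cdot\nabla_xF+\Big(-\nabla_x\phi+\frac1\eps\,v\wedge B\Big)\cdot\nabla_vF=Q(F,F).
\end{equation}
The magnetic field $B(x)$ and the electric potential $\phi(x)$ are given, $v\in\R^3$, and
\begin{equation}\label{Qdef}
Q(f,g)=\dv_v\big(A[f]\nabla_vg-g\dv_vA[f]\big)=A[f]:\nabla_v^2g+8\pi fg,
\end{equation}
where $A[f]=a*_vf$ and $a(z)=|z|^{-3}(|z|^2I_3-z\otimes z)$. The entropy balance reads
\[
\frac{\mathrm d}{\mathrm dt}\iint F\log F\md v\md x+\frac1{2\eps^2}\iiint FF_*\,\big|a(v-v_*)^{1/2}(\nabla\log F-\nabla\log F_*)\big|^2\md v_*\md v\md x=0 .
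\]
One therefore expects $F$ to approach a Maxwellian whose density and temperature are constant on each magnetic surface and diffuse across these surfaces. The computation of this diffusion is the object of neoclassical theory \cite{GalSag,HinHaz,HelSig}. Its coefficients depend on the geometry of a whole surface, through the drift-kinetic equation. The theory predicts that they satisfy Onsager's symmetry \cite{SugHor}, and that collisions between identical particles produce no particle flux exactly when the field is quasi-symmetric \cite{Boo,HelSim}. These predictions rest on formal expansions.

The mathematical study of strong magnetic fields goes back to \cite{FreSon,GolSai}; for general fields without collisions see \cite{FilRod}. Bostan and Caldini-Queiros \cite{BosCal} formally averaged the Landau operator over the gyration in a uniform field. Motivated by such models, Blanc, Bostan and Boyer \cite{BBB} proved that a linear parabolic equation with a stiff transport term is governed by an averaged diffusion matrix, when the diffusion is elliptic and the fast flow preserves a metric. Their formula, evaluated on a Fokker--Planck operator in a uniform field, displays diffusion across the field lines. For Fokker--Planck collisions with a thermal bath, the drift motion on times $\eps^{-1}$ is studied in \cite{HerRod} for uniform fields and in \cite{BosVu} for curved fields. At the fluid level, Drivas, Ginsberg and Grayer \cite{DGG} reduce an anisotropic heat equation to one variable under a Diophantine condition. To our knowledge, the passage from the Landau equation to the neoclassical equations has not been proved before.

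We establish this passage for tokamaks and for non-resonant stellarators. The general scheme is classical: a high order expansion as in \cite{Caf}, followed by an $L^2$ estimate of the remainder, upgraded to $L^\infty$ by De Giorgi's method as in \cite{KGH}. The difficulty is the length of the time interval. The remainder may grow only at the rate $\eps^2$ per collision time, whereas the usual Maxwellian weight gives a rate of order one. In a tokamak the canonical angular momentum provides a better weight. A general stellarator has no such invariant. Our main observation is that none is needed. It is enough that the defect of invariance of the weight be orthogonal to all products of two collision invariants, and this can always be arranged by adding one spherical harmonic of degree three.

Section~\ref{S2} contains the statements and the formal computations. The transport matrix is studied in Section~\ref{S3}. The stability estimates are proved in Section~\ref{S4} and the approximate solutions are built in Section~\ref{S5}. The two are combined in Section~\ref{S6}. The drift-kinetic equation is solved in Appendix~\ref{App}.

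\section{Main results and formal computations}\label{S2}

The position $x$ belongs to a periodic box $\Omega$, which may be as large as we wish. The fields $B$ and $\phi$ are smooth on $\Omega$, $\dv B=0$, and we add a constant to $\phi$ so that $\phi\ge1$. An open set $U\subset\Omega$ is filled with nested magnetic surfaces. More precisely, there are smooth, positively oriented coordinates $(\psi,\vt):U\to I\times\TT^2$, where $\TT^2=\R^2/\mathbb Z^2$, in which
\begin{equation}\label{geo}
\begin{gathered}
\mathrm dx=\mathrm d\psi\md\vt,\qquad B=\varpi(\psi)\cdot\partial_\vt\neq0,\qquad \phi=\phi(\psi),\\
|B|\text{ is constant on none of the surfaces }\{\psi\}\times\TT^2.
\end{gathered}
\end{equation}
These are Hamada's coordinates \cite{Ham}. Either $I$ is an open interval and $U$ is a toroidal shell, or $I$ is a circle and $U=\Omega$. We always assume \eqref{geo} and one of the following conditions.
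\begin{itemize}
\item[(T)] \emph{Tokamak.} The field $\partial_{\vt_2}$ generates Euclidean motions, and $\varpi_1$ does not vanish.
\item[(S)] \emph{Stellarator.} The vectors $\varpi(\psi)$ are multiples of a fixed $\omega\in\R^2$ such that $|\omega\cdot m|\ge c|m|^{-d}$ for some $c,d>0$ and all $m\in\mathbb Z^2\setminus\{0\}$.
\end{itemize}
No symmetry is required in (S). Let $I_0=I$ if $I$ is a circle, and let $I_0\subset I$ be a compact interval of positive length otherwise. We call $\{\psi\in I_0\}$ the \emph{core}. Here is a short form of our result; the precise statements are Theorems~\ref{ThD} and~\ref{Main}.

\begin{thmu}
Let $n(t,\psi)>0$ and $\Theta(t,\psi)>0$ be the density and temperature of a smooth solution of the neoclassical system \eqref{limit} on $[0,t_*]\times I_0$. For small $\eps$, equation \eqref{Landau} has a solution $F^\eps\ge0$ in the core such that
\[
\Big|F^\eps-\frac{n}{(2\pi\Theta)^{3/2}}\,e^{-|v|^2/(2\Theta)}\Big|\le C\eps\,(1+|v|)^{-8},\qquad 0\le t\le t_* .
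\]
\end{thmu}

We first explain where the limit system comes from. Put $\jv=(1+|v|^2)^{1/2}$ and
\[
T=v\cdot\nabla_x-\nabla\phi\cdot\nabla_v,\quad G=(v\wedge B)\cdot\nabla_v,\quad Z=T+\frac G\eps,\quad H=\frac{|v|^2}2+\phi,\quad \ee=(1,H).
\]
We have $TH=GH=0$. Centered Maxwellians are parametrized by $W\in\R\times(-\infty,0)$:
\[
M_W=e^{W\cdot\ee}=\frac{n}{(2\pi\Theta)^{3/2}}e^{-|v|^2/(2\Theta)},\qquad
\mathcal U(\psi,W)=\int\ee\,M_W\md v=\Big(n,\ \frac32n\Theta+n\phi\Big),
\]
with $\Theta=-1/W_2$. Given $M=M_W$, the linearized collision operator and the scalar product on the surface $\psi$ are
\[
Lk=-\frac{Q(M,Mk)+Q(Mk,M)}M,\qquad (g,h)_\psi=\int_{\TT^2}\int_{\R^3}gh\,M\md v\md\vt .
\]
On $U$ we write $b=B/|B|$, $\xi=v\cdot b$ and $\tau=|v\wedge b|^2/2$. We denote by $\Pi$ the average over the rotations of $v$ around $b$. A function with $\Pi g=g$ is called \emph{gyrotropic}; it depends only on $(x,\xi,\tau)$. In these variables we define
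\begin{equation}\label{calT}
\cT=\xi\,b\cdot\nabla_x+(\dv b)\,\tau(\partial_\xi-\xi\partial_\tau),\qquad P_2=\xi^2-\tau,\qquad P_3=\xi^3-3\xi\tau .
\end{equation}
The operator $\cT$ describes the motion of guiding centers along field lines, and $P_2$, $P_3$ are harmonic polynomials in $v$. The field $J=|\varpi|^{-2}(\varpi_2\partial_{\vt_1}-\varpi_1\partial_{\vt_2})$ satisfies
\begin{equation}\label{J}
J\wedge B=\nabla\psi,\qquad \dv J=0,\qquad (B\cdot\nabla)J=(J\cdot\nabla)B .
\end{equation}
For $X\in\R^2$ we set
\[
j_X=(X\cdot\ee)\,v\cdot J,\qquad s_X=(X\cdot\ee)\,P_2\,J\cdot\nabla\log|B| .
\]
Now insert $F=M_W(1+\eps k_1+\eps^2k_2+\cdots)$ in \eqref{Landau}, with $W=W(t,\psi)$. The orders $1$ and $\eps$ give
\[
TM+G(Mk_1)=0,\qquad T(Mk_1)+MLk_1+G(Mk_2)=0 .
\]
By the first equation $k_1=j_X+g_X$, where $X=\partial_\psi W$ and $g_X$ is gyrotropic. Applying $\Pi$ to the second one eliminates $k_2$ and leaves the drift-kinetic equation
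\begin{equation}\label{DKE}
\cT g_X+\Pi Lk_X=-s_X,\qquad k_X:=j_X+g_X,\qquad (g_X,\ee)_\psi=0 ,
\end{equation}
in which the last condition is a normalization. The solvability condition at order $\eps^2$ will turn out to be the neoclassical system
\begin{equation}\label{limit}
\partial_t\,\mathcal U(\psi,W)=\partial_\psi\big(D(\psi,W)\,\partial_\psi W\big),\qquad D(\psi,W)X\cdot Y:=(Lk_X,k_Y)_\psi .
\end{equation}
A surface is called \emph{quasi-symmetric} if $\eta\cdot\partial_\vt|B|=0$ on it for some constant $\eta\in\R^2\setminus\{0\}$. In case (T) all surfaces have this property.

\begin{thm}\label{ThD}
Equation \eqref{DKE} has a unique gyrotropic solution in the class $\cP$ of Section~\ref{S3}. The matrix $D$ is symmetric, depends smoothly on $(\psi,W)$, and has the following properties.
\begin{enumerate}
\item For all $X\in\R^2$,
\begin{equation}\label{classical}
DX\cdot X\ge\kappa_{\rm cl}\,\Theta^2X_2^2,\qquad \kappa_{\rm cl}=\frac{4\,n^2}{3\sqrt{\pi\Theta}}\int_{\TT^2}\frac{|\nabla\psi|^2}{|B|^2}\md\vt .
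\end{equation}
\item On a surface which is not quasi-symmetric, $D$ is positive definite.
\item On a quasi-symmetric surface, $D_{11}=D_{12}=0$. If all surfaces are quasi-symmetric, \eqref{limit} becomes
\begin{equation}\label{heat}
\partial_tn=0,\qquad \tfrac32\,n\,\partial_t\Theta=\partial_\psi\big(\kappa(\psi,n,\Theta)\,\partial_\psi\Theta\big),\qquad \kappa=D_{22}/\Theta^2\ge\kappa_{\rm cl}.
\end{equation}
\end{enumerate}
\end{thm}

When $I_0$ is an interval, particles and heat enter and leave the core. We supply them by a bounded gain and loss term acting only outside the core. We thus consider on $\Omega\times\R^3$ the Cauchy problem
\begin{equation}\label{Cauchy}
\eps^2\partial_tF+ZF=Q(F,F)+\eps^2\varsigma F,\qquad F(0)=\Fin,
\end{equation}
with $\varsigma=0$ in the core. If $I$ is a circle, then $\varsigma\equiv0$ and this is the Cauchy problem for \eqref{Landau}. We write $\|f\|_m=\sup\jv^m|f|$, the supremum being taken over all the variables of $f$. By a \emph{solution} we mean a continuous function with $\|F\|_{28}<\infty$ and $\nabla_vF$ square integrable on bounded sets, which satisfies the equation in the sense of distributions.

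\begin{thm}\label{Main}
Let $W\in C^\infty([0,t_*]\times I_0)$, with $W_2<0$, be a solution of \eqref{limit}, and let $N\ge13$ be an integer. There are constants $C,\eps_0>0$, a smooth function $W^1(t,\psi)$ and, for each $\eps\in(0,\eps_0)$, smooth functions $\Fa$ and $\varsigma$ on $[0,t_*]\times\Omega\times\R^3$ with the following properties.
\begin{enumerate}
\item We have $|\varsigma|\le C$. In the core, $\varsigma=0$ and
\[
\big|\Fa-M_W\big(1+\eps k_{\partial_\psi W}+\eps W^1\cdot\ee\big)\big|\le C\eps^2\jv^{-8}.
\]
\item There exist functions $\Fin\ge0$ of class $C^2$ such that
\begin{equation}\label{data}
\sum_{|\gamma|\le2}\big\|\partial^\gamma_{x,v}\big(\Fin-\Fa(0)\big)\big\|_{30}\le\eps^N .
\end{equation}
For each of them, \eqref{Cauchy} has a nonnegative solution on $[0,t_*]$.
\item Every solution $F^\eps$ of \eqref{Cauchy} with such an initial datum satisfies
\[
\|F^\eps-\Fa\|_8\le C\eps^{N-10}.
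\]
\end{enumerate}
\end{thm}

No smallness is asked of $W$ or $t_*$. In case (T), the datum $\Fin$ does not have to be symmetric. If $I$ is a circle, \eqref{heat} has a global smooth solution for all smooth positive initial profiles, by the maximum principle and \cite{LSU}. If no surface is quasi-symmetric, \eqref{limit} is a symmetric, strictly parabolic system, and local existence is standard.

\begin{remark}
The theorem has three limitations. The data are well prepared, in contrast with the linear theory of \cite{BBB}. The fields are external, so that the instabilities responsible for turbulent transport are absent. Finally, the magnetic axis lies outside the core, and non-symmetric fields with a variable rotational transform are not covered. For such fields, $J$ is in general already singular on the rational surfaces \cite{New,Grad}.
\end{remark}

\section{The transport matrix}\label{S3}

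The functions $1,v_1,v_2,v_3,|v|^2$ and their linear combinations are the \emph{collision invariants}. For such a function $p$,
\begin{equation}\label{cons}
\int\big(Q(f,g)+Q(g,f)\big)\,p\md v=0 .
\end{equation}
The operator $L$ is symmetric in $L^2(M\md v)$ and commutes with the orthogonal transformations of $v$. Its kernel consists of the collision invariants, and
\begin{equation}\label{Dir}
\int hLh\,M\md v=\frac12\iint MM_*\,a(v-v_*)(\nabla h-\nabla h_*)\cdot(\nabla h-\nabla h_*)\md v_*\md v .
\end{equation}
We write $h=h^0+h^\perp$, where $h^0$ is the orthogonal projection on the kernel. Let $\sigma(v)$ be the symmetric matrix defined by $\sigma\eta\cdot\eta=\jv^{-3}(|\eta|^2+|v\wedge\eta|^2)$. We use two results from \cite[Section~2]{Guo}. By scaling, they hold uniformly for $(n,\Theta)$ in compact subsets of $(0,\infty)^2$:
\begin{equation}\label{coer}
c\,\sigma\le A[M]\le C\sigma,\qquad
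\int hLh\,M\md v\ge c\int\big(\sigma\nabla h^\perp\cdot\nabla h^\perp+\jv^{-1}|h^\perp|^2\big)M\md v .
\end{equation}
Since $|a(z)|\le|z|^{-1}$ and $|\dv a(z)|=2|z|^{-2}$, we also have
\begin{equation}\label{Abounds}
|A[f]|\le C\|f\|_{L^1_v\cap L^2_v},\quad |\dv_vA[f]|\le C\|f\|_8\jv^{-2},\quad |A[f]\eta\cdot\eta|\le C\|f\|_8\,\sigma\eta\cdot\eta .
\end{equation}
For the last bound it suffices to take $f=\jv^{-8}$. Then $v$ is an eigenvector of $A[f]$, and both $\operatorname{tr}A[f]$ and $A[f]v\cdot v=\int a(v-v_*)v_*\cdot v_*\,f_*\md v_*$ are $O(\jv^{-1})$.

\begin{pro}\label{gyro}
Let $W$ be a smooth function of $\psi$, $X=\partial_\psi W$ and $M=M_W$. For gyrotropic $g$,
\begin{equation}\label{ident}
TM+G(Mj_X)=0,\qquad \Pi T(Mj_X)=Ms_X,\qquad \Pi T(Mg)=M\cT g .
\end{equation}
The operator $\cT$ acts on each surface separately and is skew-symmetric for $(\cdot,\cdot)_\psi$. If $c=c(x,|v|^2)$, then
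\begin{equation}\label{Tc}
\cT c=\xi\,b\cdot\nabla_xc,\qquad \cT(c\,|B|\xi)=\xi^2B\cdot\nabla_xc+c\,P_2\,B\cdot\nabla\log|B| .
\end{equation}
\end{pro}

\begin{proof}
We have $TM=M(X\cdot\ee)\,v\cdot\nabla\psi$ and $G(v\cdot J)=-v\cdot\nabla\psi$, which gives the first identity. Next, $\Pi v=\xi b$ and $\Pi(v\otimes v)=\tau I_3+P_2\,b\otimes b$. The fields $b$ and $J$ are orthogonal to $\nabla\psi$ and $\nabla\phi$. Hence $\Pi[(v\cdot\nabla\psi)(v\cdot J)]=0$ and, by \eqref{J},
\begin{equation}\label{TvJ}
T(v\cdot J)=v\otimes v:\nabla J,\qquad \Pi T(v\cdot J)=P_2\,b\cdot(b\cdot\nabla)J=P_2\,J\cdot\nabla\log|B| .
\end{equation}
Since $M\,X\cdot\ee$ is a function of $(\psi,H)$, the second identity follows. The third one comes from the chain rule, because $\Pi T\xi=\tau\dv b$ and $\Pi T(\xi^2/2+\tau)=0$.

The vector field $\cT$ annihilates $\psi$ and $|v|^2=\xi^2+2\tau$. Its divergence for the measure $\mathrm d\vt\md\xi\md\tau$ is $\xi\dv b-\xi\dv b=0$, so it is skew-symmetric. Finally, \eqref{Tc} follows from $\dv b=-b\cdot\nabla\log|B|$.
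\end{proof}

In case (T), we call a function on $U$ or $U\times\R^3$ \emph{admissible} if it is invariant under the symmetry group, acting on $x$ and $v$. In case (S) all functions are admissible. The operators $T,G,\Pi,Q$ preserve admissibility. By Fourier series in $\vt$, both (T) and (S) imply the following statement.
\begin{itemize}
\item[(M)] If $r$ is smooth and admissible, with zero mean on a surface, then $B\cdot\nabla c=r$ has a unique admissible smooth solution with zero mean on that surface. It depends smoothly on $\psi$ and on any other parameters, if $r$ does.
\end{itemize}
In particular, by \eqref{geo}, $B\cdot\nabla|B|$ does not vanish identically on any surface.

We denote by $\cP$ the class of smooth admissible functions of $(x,v)\in U\times\R^3$ and of finitely many parameters, all of whose derivatives are $O(e^{\delta|v|^2})$ for every $\delta>0$, locally uniformly in the other variables. The parameters may include $W$. By \eqref{Qdef}, the class $M_W\cP$ is stable under $Q$. It is also stable under $T$, $G$, $\Pi$ and differentiation in the parameters. Up to sign, $G$ is $|B|$ times the derivative in the angle of rotation around $b$. It is therefore invertible on $\cP\cap\ker\Pi$, and its inverse maps polynomials in $v$ to polynomials.

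The next result is proved in Appendix~\ref{App}.

\begin{pro}\label{PropDKE}
Let $S\in\cP$ be gyrotropic, with $(S,\ee)_\psi=0$ for all values of $\psi$ and of the parameters. There is a unique gyrotropic $g\in\cP$ such that
\[
(\cT+L)g=S,\qquad (g,\ee)_\psi=0 .
\]
Its restriction to a surface, for given parameters, depends only on the corresponding restriction of $S$.
\end{pro}

\begin{proof}[Proof of Theorem~\ref{ThD}]
The function $S=-s_X-\Pi Lj_X$ is orthogonal to $\ee$, because $P_2$ has zero spherical means and $L\ee=0$. Thus $g_X$ exists, and $D$ is smooth and symmetric.

1. Since $L$ commutes with $\Pi$, the quantity $DX\cdot X$ is at least the contribution of $(1-\Pi)k_X=(X\cdot\ee)\,v\cdot J_\perp$, where $|J_\perp|=|\nabla\psi|/|B|$. Up to a collision invariant, this function is $X_2\,\varphi\cdot J_\perp$ with $\varphi=v|v|^2/2$. With $z=v-v_*$ and $V=(v+v_*)/2$, one finds
\[
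\sum_i a(z)(\nabla\varphi_i-\nabla\varphi_{i*})\cdot(\nabla\varphi_i-\nabla\varphi_{i*})=|z|^{-1}\big(2(V\cdot z)^2+|V\wedge z|^2\big).
\]
Under $MM_*/n^2$, the variables $V$ and $z$ are independent Gaussians with covariances $\frac\Theta2I_3$ and $2\Theta I_3$. The mean of the last expression is thus $8\Theta^{3/2}/\sqrt\pi$. By \eqref{Dir} and isotropy, $\int\varphi_iL\varphi_l\,M\md v=\frac4{3\sqrt\pi}n^2\Theta^{3/2}\delta_{il}$, and \eqref{classical} follows.

2. Suppose that $DX\cdot X=0$ with $X\ne0$. Then $X_2=0$, and we may take $X=(1,0)$. At each point $k_X$ is a collision invariant, so $g_X=c_0+c_1|B|\xi+c_2|v|^2$ with admissible coefficients. By \eqref{Tc}, the even part of \eqref{DKE} is
\[
\xi^2B\cdot\nabla c_1+P_2\,(J+c_1B)\cdot\nabla\log|B|=0 .
\]
As $\xi^2$ and $P_2$ are linearly independent, $c_1$ is constant by (M), and $(J+c_1B)\cdot\nabla|B|=0$. The surface is quasi-symmetric.

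3. On a quasi-symmetric surface, $\eta$ cannot be parallel to $\varpi$. Hence $(J+cB)\cdot\nabla|B|=0$ for some constant $c$. For $X=(1,0)$ the function $g_X=c|B|\xi$ then solves \eqref{DKE}, and $Lk_X=0$.
\end{proof}

The expansion will produce the matrix $D$ in a different form. The equality of the two forms is Onsager's symmetry. As in \cite{SugHor}, it comes from reversing the velocities.

\begin{pro}\label{Onsager}
For all $X,Y\in\R^2$ we have $DX\cdot Y=(Lk_X,j_Y)_\psi-(g_X,s_Y)_\psi$.
\end{pro}

\begin{proof}
Call the right-hand side $d(X,Y)$. By \eqref{DKE} and the skew-symmetry of $\cT$, we have $d(X,X)=(Lk_X,k_X)_\psi$. It remains to see that $d$ is symmetric. Put $\check g(v)=g(-v)$. This reflection commutes with $L$ and anticommutes with $\cT$, while $s_Y$ is even and $j_Y$ is odd. Thus $s_Y=\cT\check g_Y-\Pi L(\check g_Y-j_Y)$, and
\[
d(X,Y)=\big((\cT+L)g_X,\check g_Y\big)_\psi+(Lj_X,j_Y)_\psi .
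\]
Both terms are symmetric in $(X,Y)$.
\end{proof}

\subsection{Examples}

Consider an axisymmetric field $B=\nabla\chi\wedge\nabla\varphi+\mathcal I\,\nabla\varphi$, where $\varphi$ is now the toroidal angle. We work in a region where the level curves of $\chi$ in the meridian plane are regular, closed and nested. The projection of the flow of $B$ on this plane is periodic. Let $\vt_1$ be the time along it, divided by the period. Let $\vt_2=\varphi/2\pi-u(\chi,\vt_1)$, with $u$ chosen so that $B\cdot\nabla\vt_2$ depends only on $\chi$. Up to sign, let $\psi$ be the enclosed volume. Since $B$ and $\partial_\varphi$ preserve the volume, the Jacobian is one. We multiply $B$ by a cutoff function of $\psi$, shrink $I$, and place the field in a large box. Then \eqref{geo} and (T) hold, with an arbitrary safety factor, as soon as $|B|$ varies on each surface. In \eqref{heat}, $\kappa_{\rm cl}$ is the surface average of Braginskii's perpendicular conductivity \cite{Bra}. The rest,
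\[
\kappa-\kappa_{\rm cl}=\Theta^{-2}(L\Pi k_X,\Pi k_X)_\psi,\qquad X=(0,1),
\]
is the neoclassical ion heat conductivity of \cite{HinHaz}, for the full linearized Landau operator.

Any volume preserving embedding of $I\times\TT^2$ defines a field $B=\omega\cdot\partial_\vt$ of type (S), provided $|B|$ varies on each surface. For instance, on the unit box take $x=(\psi+\sin2\pi\vt_1+\sin2\pi\vt_2,\vt_1,\vt_2)$. Here $I$ is a circle and
\[
|B|^2=|\omega|^2+4\pi^2(\omega_1\cos2\pi\vt_1+\omega_2\cos2\pi\vt_2)^2 .
\]
This function has isolated maxima on $\TT^2$, so no surface is quasi-symmetric. Density and temperature both diffuse, although the collisions conserve momentum.

\section{Well posedness of the remainder equation and uniform estimates}\label{S4}

A \emph{profile} is a smooth map $W:[0,t_*]\times I\to\R\times(-\infty,0)$. If $I$ is an interval, we require it to be equal to a constant $W_\infty$ for $\psi$ outside a compact subset of $I$, and we extend it by $W_\infty$ to $\Omega\setminus U$.

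In this section $(W^\eps)$ is a family of profiles, bounded in $C^\infty$, with values in a fixed compact set, and constant outside a fixed compact subset of $I$. We write $M=M_{W^\eps}$. We are also given smooth functions $\Fa$ and $\varsigma$, depending on $\eps$, such that
\begin{equation}\label{back}
\sum_{|\gamma|\le2}|\partial_v^\gamma(\Fa-M)|\le C\eps M^{3/4},\qquad|\varsigma|\le C .
\end{equation}
The constants $c$ and $C$ do not depend on $\eps$, which is assumed small. We begin with the construction of the weight.

\begin{pro}\label{weight}
There are polynomials $K,R,R'$ in $v$, of bounded degree and with smooth, uniformly bounded coefficients in $(t,x)$, such that
\[
(\eps^2\partial_t+Z)\big(M(1+\eps K)\big)=M(\eps R+\eps^2R')
\]
and, at every point $(t,x)$,
\begin{equation}\label{orth}
\int p\,q\,R\,M\md v=0\qquad\text{for all collision invariants }p,q .
\end{equation}
\end{pro}

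\begin{proof}
Let $X=\partial_\psi W^\eps$ and $K_1=j_X+c(t,x)P_3$, where $c$ is to be chosen. By \eqref{ident}, $TM+G(MK_1)=0$ and $\Pi T(MK_1)=MR$, with
\[
R=s_X+\cT(cP_3)=s_X+(b\cdot\nabla c)\,(\xi^4-3\xi^2\tau)+c\,(\dv b)\,(6\xi^2\tau-3\tau^2).
\]
Let $K_2$ be the polynomial such that $\Pi K_2=0$ and $G(MK_2)=-(1-\Pi)T(MK_1)$. The required identity holds with $K=K_1+\eps K_2$ and $MR'=T(MK_2)+\partial_t(M(1+\eps K))$.

We turn to \eqref{orth}. Since $R$ is gyrotropic, we may replace $pq$ by $\Pi(pq)$. As $3\tau=|v|^2-P_2$, this is the sum of an odd function, a radial function and a multiple of $P_2$. The odd part does not contribute, because $R$ is even.

Under $M/n$, the variables $\xi/\sqrt\Theta$ and $\tau/\Theta$ are independent, with standard normal and standard exponential laws. The two quartic polynomials in $R$ therefore have means $(3-3)\Theta^2$ and $(6-6)\Theta^2$. Being homogeneous, they have zero spherical means, and so does $s_X$. Hence the radial part does not contribute either.

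One condition is left. The same laws give
\[
\int(\xi^4-3\xi^2\tau)P_2M\md v=9n\Theta^3,\qquad \int(6\xi^2\tau-3\tau^2)P_2M\md v=18n\Theta^3 .
\]
Define $\beta(t,\psi)$ by $\int(X\cdot\ee)P_2^2M\md v=9n\Theta^3\beta$. Using $\dv b=-b\cdot\nabla\log|B|$, we obtain
\[
\int P_2RM\md v=9n\Theta^3\,|B|\,\Big(B\cdot\nabla\frac{c}{|B|^2}-\beta\,J\cdot\nabla\frac1{|B|}\Big).
\]
The function $J\cdot\nabla|B|^{-1}$ is a derivative in $\vt$, so its mean on each surface is zero. By (M) there is a smooth $c_0$ with $B\cdot\nabla c_0=J\cdot\nabla|B|^{-1}$. We take $c=\beta|B|^2c_0$.

The polynomials $K,R,R'$ vanish where $W^\eps$ is locally constant, and we extend them by zero outside $U$.
\end{proof}

The polynomial factors cannot be controlled at large velocities by \eqref{coer} alone. We compensate for them by adding a small algebraic tail to the weight. The dissipativity of the Landau operator for such weights is known from \cite{CarMis}. Put
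\[
\cM_0=M(1+\eps K),\qquad\varrho=H^{-26},\qquad\cM=\cM_0+\eps^2\varrho .
\]
Where $\eps|K|\ge1/2$, we have $\eps|K|M\le4\eps^3|K|^3M\le C\eps^3\varrho$. Consequently
\begin{equation}\label{Mbounds}
\tfrac12(M+\eps^2\varrho)\le\cM\le C\jv^{-52}.
\end{equation}
We consider continuous functions $F$ such that
\begin{equation}\label{close}
\|F-\Fa\|_8\le\eps^2 .
\end{equation}
Then $\|F-M\|_8\le C\eps$. By \eqref{coer} and \eqref{Abounds}, whatever the sign of $F$,
\begin{equation}\label{ell}
c\,\sigma\le A[F]\le C\sigma .
\end{equation}

\begin{pro}\label{energy}
Assume \eqref{close}. Fix $(t,x)$, let $\int\varrho\,(h^2+\sigma\nabla h\cdot\nabla h)\md v<\infty$, and put $f=\cM h$. Then
\begin{equation}\label{key}
\int\big(Q(F,f)+Q(f,\Fa)\big)h\md v-\frac12\int h^2(\eps^2\partial_t+Z)\cM\md v\le C\eps^2\int h^2M\md v .
\end{equation}
\end{pro}

\begin{proof}
By density and \eqref{Abounds}, we may assume that $h\in C_c^\infty(\R^3)$. We use the norms
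\[
|h|_M^2=\int h^2M,\qquad|h|_m^2=\int\jv^m(h^2+|\nabla h|^2)M,\qquad|h|_\varrho^2=\int\jv^{-3}(h^2+|\nabla h|^2)\varrho .
\]
Below, $m$ is a large fixed number, and we note that $|h^0|_m\le C|h|_M$. Since $Z\varrho=0$, and by \eqref{cons}, the left-hand side of \eqref{key} is the sum of
\begin{gather*}
E_1=\int\big(Q(\Fa,\cM_0h)+Q(\cM_0h,\Fa)\big)h^\perp,\qquad E_2=\int Q(F-\Fa,\cM_0h)\,h,\\
E_3=\eps^2\int Q(F,\varrho h)\,h,\qquad E_4=\eps^2\int Q(\varrho h,\Fa)\,h,\qquad E_5=-\frac12\int h^2(\eps R+\eps^2R')M .
\end{gather*}

\emph{The terms $E_1$ and $E_2$.} The bracket in $E_1$ equals
\[
-MLh+Q(\Fa-M,\cM_0h)+\eps Q(M,MKh)+Q(\cM_0h,\Fa-M)+\eps Q(MKh,M).
\]
The divergence form of $Q$ gives
\[
\Big|\int Q(f_1,f_2)\,u\Big|\le\big(\|A[f_1]\|_{L^\infty}+\|\dv A[f_1]\|_{L^\infty}\big)\int(|f_2|+|\nabla f_2|)\,|\nabla u| .
\]
For $f_1=\cM_0h$ or $MKh$, the first factor is at most $C|h|_0$, by the first bound in \eqref{Abounds} applied to $f_1$ and $\nabla f_1$. For the other choices of $f_1$ it is at most $C\|f_1\|_8$. We apply the Cauchy--Schwarz inequality so that $h^\perp$ carries the weight $\jv^{-3}M$. With \eqref{coer}, \eqref{back} and \eqref{close}, this yields
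\[
E_1\le-c|h^\perp|_{-3}^2+C\eps|h|_m|h^\perp|_{-3},\qquad|E_2|\le C\eps^2|h|_m^2 .
\]

\emph{The terms $E_3$ and $E_4$.} An integration by parts gives
\[
\eps^{-2}E_3=-\int\varrho\,A[F]\nabla h\cdot\nabla h+\frac12\int h^2Q(F,\varrho).
\]
By \eqref{ell}, $\operatorname{tr}A[F]\ge c\jv^{-1}$ and $A[F]v\cdot v\le C\jv^{-1}$. Hence
\[
\frac{Q(F,\varrho)}\varrho=-26\,\frac{\operatorname{tr}A[F]}H+26\cdot27\,\frac{A[F]v\cdot v}{H^2}+8\pi F\le-c\jv^{-3}+C\jv^{-5}.
\]
The last term is absorbed outside a fixed ball. We deduce that $E_3\le-c\eps^2|h|_\varrho^2+C\eps^2|h|_M^2$. The second form of $Q$ in \eqref{Qdef} gives
\[
|E_4|\le C\eps^2\|\varrho h\|_{L^1\cap L^2}|h|_M\le C\eps^2|h|_\varrho|h|_M .
\]

\emph{The term $E_5$.} By \eqref{orth}, $\int h^2RM=\int(h+h^0)h^\perp RM$. Therefore
\[
|E_5|\le C\eps|h|_m|h^\perp|_{-3}+C\eps^2|h|_m^2 .
\]

We add these bounds and use Young's inequality:
\[
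E_1+\dots+E_5\le-c|h^\perp|_{-3}^2-c\eps^2|h|_\varrho^2+C\eps^2|h|_m^2 .
\]
For every $\delta>0$ we have $\jv^mM\le\jv^{-3}(\delta\varrho+C_\delta M)$, so that
\[
|h|_m^2\le\delta|h|_\varrho^2+C_\delta\big(|h^\perp|_{-3}^2+|h|_M^2\big).
\]
We conclude by taking first $\delta$, then $\eps$, small enough.
\end{proof}

We shall use two known theorems. The first is due to J.-L.~Lions \cite[Chapter~III]{Lions}. Let $\Phi$ be a subspace of a Hilbert space $\mathcal H$, and $E$ a bilinear form on $\mathcal H\times\Phi$, continuous in its first argument, with $E(\varphi,\varphi)\ge c\|\varphi\|^2$ on $\Phi$. Then every continuous linear form on $\mathcal H$ agrees on $\Phi$ with $E(u,\cdot)$ for some $u\in\mathcal H$.

The second is the H\"older estimate of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Let $\mathcal Q_s=(-s^2,0]\times\{|x|<s^3\}\times\{|v|<s\}$. Let $u\in L^\infty_tL^2_{x,v}\cap L^2_{t,x}H^1_v$ be a weak solution in $\mathcal Q_1$ of
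\[
\partial_tu+v\cdot\nabla_xu=\dv_v(\mathsf A\nabla_vu)+\mathsf B\cdot\nabla_vu+\mathsf s,
\]
where the coefficients are measurable, $\mathsf A$ is symmetric, $\Lambda^{-1}I_3\le\mathsf A\le\Lambda I_3$ and $|\mathsf B|\le\Lambda$. Then, for some $\alpha>0$ and $C$ depending only on $\Lambda$,
\begin{equation}\label{DG}
\|u\|_{C^\alpha(\mathcal Q_{1/2})}\le C\big(\|u\|_{L^2(\mathcal Q_1)}+\|\mathsf s\|_{L^\infty(\mathcal Q_1)}\big).
\end{equation}

\begin{pro}\label{linear}
Assume that \eqref{close} holds on $[0,t_1]$, with $t_1\le t_*$, and that $\|r\|_{28}<\infty$. The problem
\begin{equation}\label{lin}
\eps^2\partial_tf+Zf=Q(F,f)+Q(f,\Fa)+\eps^2\varsigma f+r,\qquad f(0)=0,
\end{equation}
has a unique solution on $[0,t_1]$, and
\begin{equation}\label{Linf}
\|f\|_8\le C\eps^{-9}\|r\|_{28}.
\end{equation}
Moreover $\|f\|_{28}$, the local $L^2$ norms of $\nabla_vf$ and the local H\"older norms of $f$ are bounded in terms of $\eps$ and $\|r\|_{28}$, uniformly in $F$.
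\end{pro}

\begin{proof}
\emph{Step 1: fixed $\eps$.} Omit first the term $Q(f,\Fa)$. What is left is a linear kinetic Fokker--Planck equation, for which
\[
-\int Q(F,u)\,u\md v=\int\big(A[F]\nabla u\cdot\nabla u-4\pi Fu^2\big)\md v .
\]
As in \cite[Appendix~A]{Deg}, Lions' theorem gives a solution with $f$ and $\sigma^{1/2}\nabla_vf$ in $L^2$. The energy identity for positive parts gives uniqueness and the comparison principle. Here and below, energy identities are justified by mollifying in $(t,x)$ and truncating with functions of $H$, which commute with $Z$.

We have $ZH=0$ and $|Q(F,H^{-14})|\le CH^{-14}$. Comparison with functions $\pm y(t)H^{-14}$ therefore gives $\|f(t)\|_{28}\le C_\eps\int_0^t\|r(s)\|_{28}\md s$. Since
\begin{equation}\label{nonloc}
\|Q(f,\Fa)\|_{28}\le C\|f\|_8
\end{equation}
at each time, the omitted term is restored by Picard iteration. The function $f^2/\varrho$ is integrable, and testing with $f/\varrho$ bounds the integral of $\varrho^{-1}\sigma\nabla_vf\cdot\nabla_vf$.

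\emph{Step 2: the $L^2$ bound.} Let $\mathcal E(t)=\iint f^2/\cM\md v\md x$. We test \eqref{lin} with $h=f/\cM$. By Proposition~\ref{energy} and \eqref{Mbounds},
\[
\frac{\eps^2}2\,\mathcal E'\le C\eps^2\mathcal E+\mathcal E^{1/2}\Big(\iint\frac{r^2}\cM\Big)^{1/2}\le C\eps^2\mathcal E+C\eps^{-1}\|r\|_{28}\,\mathcal E^{1/2}.
\]
Hence $\mathcal E^{1/2}\le C\eps^{-3}\|r\|_{28}$ on $[0,t_1]$.

\emph{Step 3: the pointwise bound.} Write \eqref{lin} as
\[
\eps^2\partial_tf+v\cdot\nabla_xf=\dv_v(A[F]\nabla_vf)+\mathsf B\cdot\nabla_vf+\mathsf s ,
\]
where $\mathsf B=\nabla\phi-\eps^{-1}v\wedge B-\dv_vA[F]$ and $\mathsf s=(8\pi F+\eps^2\varsigma)f+Q(f,\Fa)+r$. We have $|\mathsf B|\le C\jv/\eps$ and, by \eqref{nonloc}, $\|\mathsf s\|_8\le C\|f\|_8+\|r\|_8$. For $t<0$ we extend $f$ and $\mathsf s$ by zero, and the coefficients by their initial values.

Fix a point $(t_0,x_0,v_0)$. Put $\Sigma=\sigma(v_0)^{1/2}$ and $\delta=\eps\jw^{-5/2}$. As in \cite{CSS}, we remove the anisotropy by a linear change of variables:
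\[
u(t,x,v)=f\big(t_0+\eps^2\delta^2t,\ x_0+\delta^2t\,v_0+\delta^3\Sigma x,\ v_0+\delta\Sigma v\big).
\]
We have $|\Sigma|\le1$, $|\Sigma^{-1}|\le\jw^{3/2}$ and $(\det\Sigma)^2=\jw^{-5}$. Also, $\sigma(v)$ is comparable to $\sigma(v_0)$ when $|v-v_0|\le1$. In $\mathcal Q_1$ the function $u$ solves an equation with diffusion matrix $\Sigma^{-1}A[F]\Sigma^{-1}$, drift $\delta\Sigma^{-1}\mathsf B$ and source $\delta^2\mathsf s$. Thus \eqref{DG} applies with a fixed $\Lambda$. By \eqref{Mbounds},
\[
\|u\|_{L^2(\mathcal Q_1)}^2\le C\delta^{-12}\jw^{5}\jw^{-52}\sup_t\mathcal E= C\eps^{-12}\jw^{-17}\sup_t\mathcal E .
\]
It follows that
\[
\jw^8|f(t_0,x_0,v_0)|\le C\eps^{-9}\|r\|_{28}+C\eps^2\|f\|_8 .
\]
We take the supremum and absorb the last term, which is finite by Step~1. This proves \eqref{Linf}. The H\"older bounds also follow from \eqref{DG}.
\end{proof}

\section{Multi-scale analysis}\label{S5}

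We first attach a formal solution to an arbitrary profile, at the price of a source term. We then adjust the profile so that the source vanishes in the core. Put $\zz=(1,1/H)$, which is bounded. By the Cauchy--Schwarz inequality, the matrix $\Gamma=\int\ee\otimes\zz\,M_W\md v$ has a negative determinant.

\begin{pro}\label{formal}
Let $W$ be a profile and $M=M_W$. There are $k_j\in\cP$ and smooth functions $\lambda_j(t,\psi)\in\R^2$, $j\ge1$, such that the formal series $F=M(1+\sum_{j\ge1}\eps^jk_j)$ satisfies
\begin{equation}\label{series}
\eps^2\partial_tF+ZF-Q(F,F)=\sum_{j\ge1}\eps^j(\lambda_j\cdot\zz)\,F .
\end{equation}
The coefficients $k_j$ and $\lambda_j$ depend on $W$ only through finitely many of its derivatives at $(t,\psi)$. As functions of these parameters, $k_j\in\cP$ and $\lambda_j$ is smooth. They vanish where $W$ is locally constant. Moreover
\begin{equation}\label{lambda}
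k_1=k_{\partial_\psi W},\qquad\lambda_1=0,\qquad\Gamma\lambda_2=\partial_t\,\mathcal U(\psi,W)-\partial_\psi\big(D(\psi,W)\partial_\psi W\big).
\end{equation}
\end{pro}

\begin{proof}
Put $F_0=M$, $F_j=Mk_j$ for $j\ge1$, and $F_j=0$ for $j<0$. The equation of order $\eps^{-1}$ is $GM=0$, which holds. That of order $\eps^j$ is
\begin{equation}\label{hier}
GF_{j+1}+TF_j+\partial_tF_{j-2}-\sum_{i=0}^jQ(F_i,F_{j-i})=\sum_{i=1}^j(\lambda_i\cdot\zz)F_{j-i}.
\end{equation}
For $j=0$ it is equivalent, by \eqref{ident}, to $(1-\Pi)k_1=(1-\Pi)j_X$, where $X=\partial_\psi W$.

Let $j\ge1$. Suppose that $k_i$ and $\lambda_i$ are known for $i<j$, as well as $(1-\Pi)k_j$. By \eqref{ident}, applying $\Pi$ to \eqref{hier} gives
\[
(\cT+L)\,\Pi k_j=\lambda_j\cdot\zz+S_j ,
\]
where $S_j\in\cP$ is known. We choose $\lambda_j=-\Gamma^{-1}(S_j,\ee)_\psi$. Proposition~\ref{PropDKE}, with the derivatives of $W$ as parameters, then provides $\Pi k_j$. The rest of \eqref{hier} determines $(1-\Pi)k_{j+1}$, by inverting $G$. All the stated properties except \eqref{lambda} follow by induction. For $j=1$ the equation is \eqref{DKE}, which is solvable with $\lambda_1=0$.

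It remains to compute $\lambda_2$. Take $\chi\in C_c^\infty(I;\R^2)$, put $Y=\chi'(\psi)$, and consider the formal Taylor series
\[
\Xi=\chi(\psi+\eps\,v\cdot J)\cdot\ee=\chi(\psi)\cdot\ee+\eps j_Y+\cdots .
\]
By \eqref{J} and \eqref{TvJ},
\[
Z\Xi=\eps\,\big(\chi'(\psi+\eps\,v\cdot J)\cdot\ee\big)\,v\otimes v:\nabla J .
\]
We multiply \eqref{series} by $\Xi$ and integrate in $(x,v)$. In $\iint FZ\Xi$, the term of order $\eps$ vanishes because $\dv J=0$. At order $\eps^2$ the terms containing $\chi''$ or $j_X$ are odd in $v$. Using \eqref{TvJ} for the term containing $g_X$, we get
\[
\iint(ZF)\,\Xi=-\iint FZ\Xi=-\eps^2\int(g_X,s_Y)_\psi\md\psi+O(\eps^3).
\]
Next, $\chi(\psi)\cdot\ee$ is a collision invariant and $Q(F,F)=-\eps MLk_X+O(\eps^2)$. Therefore
\[
-\iint Q(F,F)\,\Xi=\eps^2\int(Lk_X,j_Y)_\psi\md\psi+O(\eps^3).
\]
By Proposition~\ref{Onsager}, the terms of order $\eps^2$ give
\[
\int\big(\chi\cdot\partial_t\,\mathcal U+D\,\partial_\psi W\cdot\chi'\big)\md\psi=\int\chi\cdot\Gamma\lambda_2\md\psi .
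\]
Since $\chi$ is arbitrary, \eqref{lambda} follows.
\end{proof}

The corrections to the profile solve the linearization of \eqref{limit}. This system degenerates on the quasi-symmetric surfaces, but only in one component.

\begin{pro}\label{corr}
Let $\mathsf H,\mathsf D,\mathsf E,\mathsf E'$ be smooth $2\times2$ matrices on $[0,t_*]\times I_0$. Assume that $\mathsf H$ and $\mathsf D$ are symmetric, $\mathsf H>0$ and $\mathsf DX\cdot X\ge cX_2^2$. For every smooth $r$, the system
\[
\mathsf H\,\partial_tw=\mathsf D\,\partial_\psi^2w+\mathsf E\,\partial_\psi w+\mathsf E'w+r
\]
has a smooth solution on $[0,t_*]\times I_0$, provided that, when $I_0$ is an interval, $\mathsf D$ has a smooth symmetric extension with the same lower bound to a slightly larger one.
\end{pro}

\begin{proof}
If $I_0$ is an interval, we extend the coefficients to a circle, using cutoff functions to interpolate $\mathsf H$ and $\mathsf D$ with the identity. We add $\delta\,\mathsf H\,\partial_\psi^2w$ to the right-hand side and solve the resulting parabolic system with zero initial data. It suffices to bound $w$ in each $H^s$, uniformly in $\delta\in(0,1)$.

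Multiply the system by $\mathsf H^{-1}$, differentiate it $s$ times, and test with $\mathsf Hu$, where $u=\partial_\psi^sw$. For some smooth matrix $\mathsf E_s$, bounded in $C^1$, we obtain
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int\mathsf Hu\cdot u+c\int|\partial_\psi u_2|^2\le\int\mathsf E_s\,\partial_\psi u\cdot u+C\big(1+\|w\|_{H^s}^2\big).
\]
In the last integral we integrate by parts the terms containing $u_1\partial_\psi u_1$ and $u_2\partial_\psi u_1$. The only derivative left is $\partial_\psi u_2$, which is absorbed by the left-hand side. Summing over the orders up to $s$ and applying Gronwall's lemma gives the bound. Time derivatives are then estimated from the equation.
\end{proof}

\begin{pro}\label{approx}
Let $W$ and $N$ be as in Theorem~\ref{Main}. There are profiles $W^\eps$ and functions $\Fa,\varsigma$ which satisfy the assumptions of Section~\ref{S4} and the first assertion of Theorem~\ref{Main}, and such that
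\begin{equation}\label{res}
\|r^{\mathrm a}\|_{28}\le C\eps^{N+1},\qquad r^{\mathrm a}:=\eps^2\partial_t\Fa+Z\Fa-Q(\Fa,\Fa)-\eps^2\varsigma\Fa .
\end{equation}
In addition, $\Fa\ge-\eps^{N+1}\jv^{-30}$ for small $\eps$.
\end{pro}

\begin{proof}
Extend $W$ to a profile. We look for $W^\eps=W+\sum_{j=1}^{N-2}\eps^jW^j$, with smooth $W^j$ compactly supported in $I$. Expand in $\eps$ the coefficients given by Proposition~\ref{formal} for this profile:
\[
\sum_{j=2}^N\eps^{j-2}\lambda_j[W^\eps]=\sum_{j=0}^{N-2}\eps^j\Lambda_j+O(\eps^{N-1}).
\]
By \eqref{lambda} and \eqref{limit}, $\Lambda_0=0$ on $I_0$. For $j\ge1$ and $\psi\in I_0$, the vector $\Gamma\Lambda_j$ is the linearization of \eqref{limit} at $W$, applied to $W^j$, plus a smooth function determined by $W,W^1,\dots,W^{j-1}$. This linearization has the form of Proposition~\ref{corr}, with $\mathsf H=\int\ee\otimes\ee\,M_W\md v$ and $\mathsf D=D(\psi,W)$. The lower bound \eqref{classical} holds on all of $I$. We can therefore choose the $W^j$ successively so that each $\Lambda_j$ vanishes on $I_0$. We set
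\[
M=M_{W^\eps},\qquad\Fa=M\Big(1+\sum_{j=1}^{N+1}\eps^jk_j[W^\eps]\Big),\qquad\varsigma=\sum_{j=0}^{N-2}\eps^j\Lambda_j\cdot\zz .
\]
Outside $U$ we put $\Fa=M_{W_\infty}$, which is an exact solution, and $\varsigma=0$.

The equations \eqref{hier} hold for $j\le N$, and the derivatives of $W^\eps$ stay in compact sets. The remaining terms are $O(\eps^{N+1})$, with Gaussian decay in $v$. This proves \eqref{res}. The bounds \eqref{back} and the first assertion of Theorem~\ref{Main} follow from the definition of $\cP$ and from Taylor's formula.

Finally, $|\Fa-M|\le C_\delta\,\eps M^{1-\delta}$ for every $\delta>0$. At a point where $\Fa<0$ we thus have $M^\delta\le C_\delta\,\eps$. Taking $\delta=1/(2N+4)$, we find $|\Fa|\le C\eps^{N+2}M^{1/2}$ at such a point. This gives the lower bound.
\end{proof}

\section{Proof of the main theorem}\label{S6}

\begin{proof}[Proof of Theorem~\ref{Main}]
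We take $\Fa$ and $\varsigma$ from Proposition~\ref{approx}, so that the first assertion holds. For small $\eps$, the function $\Fa(0)+\eps^{N+1}\jv^{-30}$ is nonnegative and satisfies \eqref{data}.

Let $\Fin\ge0$ be any function satisfying \eqref{data}, and put $f^0=\Fin-\Fa(0)$. We have
\[
Q(F,F)-Q(\Fa,\Fa)=Q(F,F-\Fa)+Q(F-\Fa,\Fa).
\]
Hence $F=\Fa+f^0+f$ solves \eqref{Cauchy} if and only if $f$ solves \eqref{lin} with
\[
r=r[F]:=-r^{\mathrm a}-Zf^0+Q(F,f^0)+Q(f^0,\Fa)+\eps^2\varsigma f^0 .
\]
Suppose that $F$ satisfies \eqref{close}. Then \eqref{data} and \eqref{res} give $\|r[F]\|_{28}\le C\eps^{N-1}$. By \eqref{Linf}, and since $N\ge13$, the solution of \eqref{lin} obeys
\begin{equation}\label{boot}
\|f^0+f\|_8\le C\eps^{N-10}\le\tfrac12\eps^2 .
\end{equation}

\emph{Existence.} Let $\mathcal K$ be the set of continuous functions on $[0,t_*]\times\Omega\times\R^3$ which satisfy \eqref{close}. It is convex, and closed for locally uniform convergence. For $F\in\mathcal K$ let $\Psi(F)=\Fa+f^0+f$, where $f$ solves \eqref{lin} with $r=r[F]$. By \eqref{boot}, $\Psi$ maps $\mathcal K$ into itself. Its image is relatively compact, by the H\"older bounds of Proposition~\ref{linear}.

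If $F_l\to F$ in $\mathcal K$, then $A[F_l]$, $\dv_vA[F_l]$ and $r[F_l]$ converge locally uniformly. By the uniform bounds of Proposition~\ref{linear}, every limit point of the corresponding functions $f_l$ solves \eqref{lin} for $F$. That solution is unique, so $\Psi$ is continuous. The Schauder--Tychonoff theorem gives a fixed point $F^\eps$, which solves \eqref{Cauchy}.

This function also solves the linear equation $\eps^2\partial_tu+Zu=Q(F^\eps,u)+\eps^2\varsigma u$, whose diffusion matrix satisfies \eqref{ell}. The comparison principle gives $F^\eps\ge0$.

\emph{The estimate.} Let $F^\eps$ be any solution of \eqref{Cauchy}. It is continuous and $\|F^\eps\|_{28}$ is finite, so the function $t\mapsto\|F^\eps(t)-\Fa(t)\|_8$ is continuous. Its initial value is at most $\eps^N$. On every interval $[0,t_1]$ where it is at most $\eps^2$, it is at most $\eps^2/2$, by \eqref{boot}. Hence \eqref{boot} holds on $[0,t_*]$.
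\end{proof}

\begin{remark}
The theorem also justifies the neoclassical flow, which is of size $\eps$. Integrating \eqref{DKE} against $M\md v$ shows that $\int v\,g_XM\md v$ is divergence free. This vector is parallel to $B$, so by (M) it has the form $c(t,\psi)B$. Therefore, uniformly in the core,
\[
\frac1\eps\int vF^\eps\md v=\big(\partial_\psi(n\Theta)+n\,\partial_\psi\phi\big)J+c(t,\psi)B+O(\eps).
\]
\end{remark}

\appendix
\section{Proof of Proposition~\ref{PropDKE}}\label{App}

\emph{Uniqueness.} If $(\cT+L)g=0$ on a surface, then $(Lg,g)_\psi=0$. Hence $g=c_0+c_1|B|\xi+c_2|v|^2$ and $\cT g=0$. By \eqref{Tc} and (M), the three coefficients are constant and $c_1B\cdot\nabla|B|=0$. Thus $c_1=0$, and $g$ is a constant combination of $1$ and $|v|^2$. The normalization gives $g=0$.

\medskip
\emph{Reduction and notation.} We rescale $v$ by $\sqrt\Theta$ and express it in an orthonormal frame whose first vector is $b$. Then $M$ becomes the standard Gaussian $\mu$. Gyrotropic functions become functions of $\vt$ and $v=(\xi,\zeta)\in\R\times\R^2$ which are radial in $\zeta$. The class $\cP$ is unchanged. After multiplying $S$ by a constant, the equation reads $(\cT+\nu L)g=S$, where $\nu=n/\Theta^2$ and, with $A=A[\mu]$,
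\begin{align}
|B|\cT&=\xi\,\varpi\cdot\partial_\vt+\tfrac12|B|(\dv b)\big(|\zeta|^2\partial_\xi-\xi\,\zeta\cdot\nabla_\zeta\big),\label{AT}\\
Lg&=-\mu^{-1}\dv_v(\mu A\nabla_vg)-A[\mu g]:(v\otimes v-I_3)-8\pi\mu g .\label{AL}
\end{align}
We have used $Av=-\dv_vA$, which also gives $\dv_v(Av)=8\pi\mu$. All the bounds below are locally uniform in the parameters, among which we count $\psi$ and $\nu$.

Let $Y_0=\operatorname{span}\{1,|v|^2\}$. Orthogonality refers to $L^2(\mu\md v)$, at fixed $\vt$. Let $\cY$ be the Hilbert space of gyrotropic functions with the norm
\[
\|g\|_\cY^2=\iint\big(\sigma\nabla_vg\cdot\nabla_vg+\jv^{-1}g^2\big)\mu\md v\md\vt .
\]
Let $\cY_*$ be the subspace of functions orthogonal to both $\xi Y_0$ and $\xi^2Y_0$. No nonzero gyrotropic collision invariant satisfies these four conditions. Hence $g^0$ is controlled by $g^\perp$ on $\cY_*$, and $L$ is coercive there by \eqref{coer}.

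Finally, let $\cX^m$ be the Fr\'echet space of functions whose $v$-derivatives up to order $m$ lie in $L^2(e^{-\delta|v|^2}\md v\md\vt)$ for every $\delta>0$. We put $\cX^{-1}=\cX^0+\dv_v\cX^0$. These spaces are stable under multiplication by polynomials.

\medskip
\emph{Step 1: a reduced problem.} Let $S\in\cX^{-1}$ be gyrotropic and orthogonal to $Y_0$. We look for
\begin{equation}\label{red}
g\in\cY_*,\quad\ell\in L^2(\TT^2;Y_0)\qquad\text{such that}\qquad(\cT+\nu L)g=S+\xi\ell .
\end{equation}
We use smooth gyrotropic test functions whose derivatives grow polynomially in $v$. Lions' theorem gives $g\in\cY_*$ such that $(\cT+\nu L)g-S$ vanishes on the test functions lying in $\cY_*$. It also vanishes on those with values in $Y_0$, since $L$ annihilates them and $\cT$ maps them into $\xi Y_0$. Every test function orthogonal to $\xi Y_0$ is a sum of these two types. Thus \eqref{red} holds for some distribution $\ell$.

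To compute $\ell$, take the moments of \eqref{red} against $\xi Y_0$. The term $\xi\,\varpi\cdot\partial_\vt g$ drops out, because $g$ is orthogonal to $\xi^2Y_0$. So $\ell$ is bounded in $L^2$ by $\|g\|_\cY$ and a seminorm of $S$.

\medskip
\emph{Step 2: decay.} We use an Agmon type identity; for Gaussian weights and the Landau operator see \cite{StrGuo}. By Step~1 and \eqref{AL}, any solution of \eqref{red} satisfies
\[
\cT g-\nu\mu^{-1}\dv_v(\mu A\nabla_vg)=S',
\]
where $S'$ is bounded in $\cX^{-1}$ in terms of $\|g\|_\cY$ and $S$. Fix $0<q<1/4$ and put $w=\exp(q\min(|v|^2,2\rho-|v|^2))$, with $\rho$ large. This weight decays at infinity and commutes with $\cT$.

We test the equation with $w^2g$. The transport term vanishes. To justify this, truncate in $|v|$ and mollify in $\vt$; the coefficient of $\partial_\vt$ in \eqref{AT} does not depend on $\vt$. With $u=\sqrt\mu\,wg$, the diffusion term is given by
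\[
\int\mu A\nabla g\cdot\nabla(w^2g)\md v=\int\Big(A\nabla u\cdot\nabla u+\big(\tfrac14-4q^2\big)(Av\cdot v)\,u^2-4\pi\mu u^2\Big)\md v .
\]
By \eqref{coer}, its integral in $\vt$ is at least $c_q\|wg\|_\cY^2-C_q\|g\|_\cY^2$. Since $\mu w^2\le e^{-(1/2-2q)|v|^2}$, the contribution of $S'$ is at most $\|wg\|_\cY$ times a seminorm of $S'$, uniformly in $\rho$. Letting $\rho\to\infty$, for every $q<1/4$, we obtain $g\in\cX^1$.

We may now test \eqref{red} with $g$. This gives $\nu(Lg,g)_\psi=(S,g)_\psi$, which bounds $\|g\|_\cY$ in terms of $S$. Hence the solution $g=\mathcal G(S)$ of \eqref{red} is unique, and $\mathcal G$ is continuous from $\cX^{-1}$ to $\cX^1$.

\medskip
\emph{Step 3: smoothness.} Assume also that $S\in\cP$. Multiply \eqref{red} by $|B|$ and take difference quotients in $\vt$. They belong to $\cY_*$ and solve problems of the same form. The new source terms are orthogonal to $Y_0$, because $(\cT+\nu L)g$ is for every $g\in\cY_*$. By \eqref{AT} and \eqref{AL}, they are bounded in $\cX^{-1}$ when $g\in\cX^1$. By induction, all the $\vt$-derivatives of $g$ lie in $\cX^1$.

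The same argument now applies to the parameters. The only new term is $\xi\,\varpi'\cdot\partial_\vt g$, which is already controlled. So all the derivatives of $g$ in $\vt$ and the parameters are locally bounded in $\cX^1$, and $\ell$ is smooth.

Suppose that all these derivatives lie in $\cX^m$, with $m\ge1$. By \eqref{red}, the corresponding derivatives of $A:\nabla_v^2g$ lie in $\cX^{m-1}$. The matrix $A$ has bounded derivatives, and $A\ge c\jv^{-3}I_3$. The constants in the interior elliptic estimates on unit balls therefore grow polynomially with the center. Hence these derivatives of $g$ lie in $\cX^{m+1}$. By Sobolev's inequality, $g$ is smooth and has the growth required in $\cP$. In case (T) it is admissible, by uniqueness. Thus $\mathcal G(S)\in\cP$.

\medskip
\emph{Step 4: the full problem.} Let $S$ be as in the proposition, and let $c$ be a function of $\vt$ with values in $Y_0$. By \eqref{Tc},
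\[
\int p\,(\cT+\nu L)(c\,|B|\xi)\,\mu\md v=\int p\,\xi^2(B\cdot\nabla c)\,\mu\md v,\qquad p\in Y_0 .
\]
Since $(S,\ee)_\psi=0$, property (M) lets us choose $c$ so that these two moments agree with those of $S$. After subtracting $(\cT+\nu L)(c\,|B|\xi)$, we may therefore assume that $S$ is orthogonal to $Y_0$.

Now let $c\in Y_0$ be independent of $\vt$. By the same formula, $S_c=(\cT+\nu L)(c\,|B|\xi)$ is orthogonal to $Y_0$. The function
\[
g_c=c\,|B|\xi+\mathcal G(S-S_c)
\]
satisfies $(\cT+\nu L)g_c=S+\xi\ell_c$, with $\ell_c$ affine in $c$. If $\int|B|\ell_c\md\vt=0$, then (M) provides a function $p$ with values in $Y_0$ such that $B\cdot\nabla p=-|B|\ell_c$. This means that $\cT p=-\xi\ell_c$, so $g_c+p$ solves our equation.

It remains to show that the affine map $c\mapsto\int|B|\ell_c\md\vt$ of $Y_0$ is invertible. Its linear part corresponds to $S=0$. If $c$ is in the kernel, then $g_c+p$ solves the homogeneous equation, and belongs to $Y_0$ by the uniqueness argument. Its orthogonal projection on $\xi Y_0$ is $c\,|B|\xi$. Hence $c=0$.

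The required $c$ thus exists and depends smoothly on the parameters. Adding an element of $Y_0$ achieves the normalization. \qed

\begin{thebibliography}{99}\small
\bibitem{BBB} T.~Blanc, M.~Bostan, F.~Boyer, Asymptotic analysis of parabolic equations with stiff transport terms by a multi-scale approach, Discrete Contin. Dyn. Syst. 37 (2017).
\bibitem{Boo} A.~H.~Boozer, Transport and isomorphic equilibria, Phys. Fluids 26 (1983).
\bibitem{BosCal} M.~Bostan, C.~Caldini-Queiros, Finite Larmor radius approximation for collisional magnetic confinement. Part II: the Fokker--Planck--Landau equation, Quart. Appl. Math. 72 (2014).
\bibitem{BosVu} M.~Bostan, A.-T.~Vu, Long time behavior for collisional strongly magnetized plasma in three space dimensions, arXiv:2303.16669.
\bibitem{Bra} S.~I.~Braginskii, Transport processes in a plasma, Reviews of Plasma Physics 1 (1965).
\bibitem{Caf} R.~E.~Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
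\bibitem{CSS} S.~Cameron, L.~Silvestre, S.~Snelson, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{CarMis} K.~Carrapatoso, S.~Mischler, Landau equation for very soft and Coulomb potentials near Maxwellians, Ann. PDE 3 (2017).
\bibitem{Deg} P.~Degond, Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem{DGG} T.~D.~Drivas, D.~Ginsberg, H.~Grayer II, On the distribution of heat in fibered magnetic fields, arXiv:2210.09968.
\bibitem{FilRod} F.~Filbet, L.~M.~Rodrigues, Asymptotics of the three dimensional Vlasov equation in the large magnetic field limit, arXiv:1811.09087.
\bibitem{FreSon} E.~Fr\'enod, E.~Sonnendr\"ucker, Homogenization of the Vlasov equation and of the Vlasov--Poisson system with a strong external magnetic field, Asymptot. Anal. 18 (1998).
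\bibitem{GalSag} A.~A.~Galeev, R.~Z.~Sagdeev, Transport phenomena in a collisionless plasma in a toroidal magnetic system, Sov. Phys. JETP 26 (1968).
\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot, A.~F.~Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).
\bibitem{GolSai} F.~Golse, L.~Saint-Raymond, The Vlasov--Poisson system with strong magnetic field, J. Math. Pures Appl. 78 (1999).
\bibitem{Grad} H.~Grad, Toroidal containment of a plasma, Phys. Fluids 10 (1967).
\bibitem{Guo} Y.~Guo, The Landau equation in a periodic box, Comm. Math. Phys. 231 (2002).
\bibitem{Ham} S.~Hamada, Hydromagnetic equilibria and their proper coordinates, Nucl. Fusion 2 (1962).
\bibitem{HelSig} P.~Helander, D.~J.~Sigmar, Collisional Transport in Magnetized Plasmas, Cambridge University Press, 2002.
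\bibitem{HelSim} P.~Helander, A.~N.~Simakov, Intrinsic ambipolarity and rotation in stellarators, Phys. Rev. Lett. 101 (2008).
\bibitem{HerRod} M.~Herda, L.~M.~Rodrigues, Anisotropic Boltzmann--Gibbs dynamics of strongly magnetized Vlasov--Fokker--Planck equations, arXiv:1610.05138.
\bibitem{HinHaz} F.~L.~Hinton, R.~D.~Hazeltine, Theory of plasma transport in toroidal confinement systems, Rev. Mod. Phys. 48 (1976).
\bibitem{KGH} J.~Kim, Y.~Guo, H.~J.~Hwang, An $L^2$ to $L^\infty$ framework for the Landau equation, Peking Math. J. 3 (2020).
\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov, N.~N.~Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
\bibitem{Lions} J.-L.~Lions, \'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites, Springer, 1961.
\bibitem{New} W.~A.~Newcomb, Magnetic differential equations, Phys. Fluids 2 (1959).
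\bibitem{StrGuo} R.~M.~Strain, Y.~Guo, Exponential decay for soft potentials near Maxwellian, Arch. Ration. Mech. Anal. 187 (2008).
\bibitem{SugHor} H.~Sugama, W.~Horton, Entropy production and Onsager symmetry in neoclassical transport processes of toroidal plasmas, Phys. Plasmas 3 (1996).
\end{thebibliography}

\end{document}
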